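\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hZ}{\widehat{\mathbb{Z}}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\cl}[1]{\overline{\langle #1\rangle}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}

\title[On profinite rigidity amongst free-by-cyclic groups]{On profinite rigidity amongst free-by-cyclic groups: the hyperbolic case}
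\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Gromov hyperbolic free-by-cyclic group is profinitely rigid amongst free-by-cyclic groups. More precisely, every isomorphism between the profinite completions of two such groups comes from an isomorphism of the groups, up to conjugation and profinite Dehn twists. We deduce that an atoroidal element of $\Out(F_n)$ is determined up to conjugacy by its conjugacy class in $\Out(\widehat F_n)$. Together with theorems of Bridson--Piwek and Xu, the result also implies that every irreducible free-by-cyclic group is profinitely rigid amongst free-by-cyclic groups.
\end{abstract}

\maketitle

\section{Introduction}

The finite quotients of a finitely generated group $G$ are recorded by its profinite completion $\widehat G$. Let $\mathcal C$ be a class of finitely generated residually finite groups. A member of $\mathcal C$ is \emph{profinitely rigid amongst $\mathcal C$} if, up to isomorphism, no other member has the same completion. It is \emph{almost profinitely rigid amongst $\mathcal C$} if only finitely many do.

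For $3$-manifold groups these notions are now well understood. The completion detects geometry, by Wilton--Zalesskii \cite{WZ17}, and fibring, by Jaikin-Zapirain \cite{Jai20}. Liu proved almost rigidity for finite-volume hyperbolic $3$-manifolds \cite{Liu23}, and Hanany showed that isomorphisms between their completions are regular \cite{Han26}. Recently Xu proved that lattices in $\mathrm{PSL}_2(\mathbb C)$ are profinitely rigid amongst themselves \cite{Xu26}.

By a \emph{free-by-cyclic} group we mean a group $F_n\rtimes_\Phi\Z$ with $1\le n<\infty$ and \emph{monodromy} $\Phi\in\Out(F_n)$. Such a group is Gromov hyperbolic exactly when it contains no $\Z^2$, or equivalently when $\Phi$ is \emph{atoroidal}, that is, has no non-trivial periodic conjugacy class \cite{Bri00}. The group is \emph{irreducible} if $\Phi$ preserves no non-trivial proper free factor system.

Bridson--Reid asked whether free-by-cyclic groups are distinguished from one another by their finite quotients \cite{BR20}. The answer is positive amongst the groups $F_2\rtimes\Z$ \cite{BRW17}, for groups with non-trivial centre \cite{BP25}, and for a particular hyperbolic example \cite{AHLP25}. Hughes--Kudlinska proved that hyperbolicity is a profinite invariant in this class, and that an irreducible free-by-cyclic group with first Betti number one is almost profinitely rigid amongst irreducible free-by-cyclic groups \cite{HK25}. In general the answer is negative: Nyberg-Brodda has constructed counterexamples, which contain $F_2\times\Z$ \cite{NB26}.

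Our main theorem settles the hyperbolic case. It needs no assumption on the Betti number or on irreducibility, and it leaves no finite ambiguity.

\begin{thmx}\label{A}
Every hyperbolic free-by-cyclic group is profinitely rigid amongst free-by-cyclic groups.
\end{thmx}

\subsection{Profinite isomorphisms}
We can describe all of the isomorphisms between the completions. If a group splits over cyclic subgroups, then Dehn twists in the splitting can be raised to exponents in $\hZ$. We call the resulting automorphisms of the completion \emph{profinite multitwists} (Section~\ref{sec:twists}). They are the only source of flexibility.

\begin{thmx}\label{B}
Let $A$ and $B$ be free-by-cyclic groups with $A$ hyperbolic. Every isomorphism $\Theta\colon\widehat A\to\widehat B$ has the form
\[\Theta=\ad_x\circ\,\widehat\theta\circ\tau,\]
where $x\in\widehat B$, the map $\theta\colon A\to B$ is an isomorphism, and $\tau$ is a profinite multitwist of $\widehat A$. In particular, $\Aut(A)$ is dense in $\Aut(\widehat A)$. If $A$ does not split over $\Z$, then we may take $\tau=\mathrm{id}$, and $\Out(A)\to\Out(\widehat A)$ is an isomorphism.
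\end{thmx}

For hyperbolic groups with no cyclic splitting this answers the regularity question \cite[Question~1.1]{HK25}. The main tool is a local-to-global principle which does not involve fibrations.

\begin{thmx}\label{C}
Let $B$ be a torsion-free hyperbolic group which is virtually compact special, and let $S$ be a non-commutative subsemigroup of $\widehat B$. Suppose that each element of $S$ topologically generates a conjugate of the closure of an infinite cyclic subgroup of $B$. Then $S$ is conjugate into $B$.
\end{thmx}

\subsection{Applications}

\subsubsection{Irreducible free-by-cyclic groups}
The first application strengthens \cite[Theorem~A]{HK25} in three ways. The Betti number is arbitrary, the comparison is with all free-by-cyclic groups, and the word ``almost'' is removed. It also shows that irreducibility is a profinite invariant, which answers \cite[Question~1.3]{HK25}.

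\begin{corx}\label{D}
Every irreducible free-by-cyclic group is profinitely rigid amongst free-by-cyclic groups.
\end{corx}

The non-hyperbolic cases of Corollary~\ref{D} rest on \cite{BP25} and on the preprints \cite{DHKT25,Xu26}. Our other results do not use these papers.

\subsubsection{Profinite conjugacy}
By \cite[Theorem~H]{HK25}, the conjugacy class in $\Out(\widehat F_n)$ of an irreducible atoroidal element contains only finitely many $\Out(F_n)$-classes of irreducible elements. In fact it contains a single $\Out(F_n)$-class, and irreducibility is not needed.

\begin{corx}\label{E}
Let $\Phi,\Psi\in\Out(F_n)$ with $\Phi$ atoroidal. If $\Phi$ and $\Psi$ are conjugate in $\Out(\widehat F_n)$, then they are conjugate in $\Out(F_n)$.
\end{corx}

\subsection{Some unanswered questions}
Our argument depends on virtual specialness, and it says nothing about polynomially growing monodromy. Two natural questions remain open. The second is due to Nyberg-Brodda \cite{NB26}.

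\begin{question}
Is every free-by-cyclic group that contains no $F_2\times\Z$ profinitely rigid amongst free-by-cyclic groups?
\end{question}

\begin{question}
Is every free-by-cyclic group almost profinitely rigid amongst free-by-cyclic groups?
\end{question}

\subsection{Structure of the paper}
In Section~\ref{sec:prelim} we collect separability results and introduce the \emph{leaves} $\widehat B/B$. A subgroup of $\widehat B$ is conjugate into $B$ exactly when it fixes a leaf.

In Section~\ref{sec:semigroups} we prove Theorem~\ref{C}, using the Helly property for subtrees of a profinite tree.

In Section~\ref{sec:Alex} we compare the multivariable Alexander polynomials of $A$ and $B$. The starting point, an equality of elementary ideals, follows Ueki \cite{Uek18}. We exploit it through the Ax--Schanuel theorem, and this replaces the regularity hypothesis of \cite{HK25}. The resulting statement is in the spirit of Zilber's theorem on curves in abstract Jacobians \cite{Zil14}. Its one-variable case is a variant of the support problem \cite{CS97}, and is the counterpart of Hanany's regularity theorem \cite{Han26}.

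In Section~\ref{sec:orbits} we show that exponentially growing strata give semigroups to which Theorem~\ref{C} applies. The idea of matching periodic orbits through Lefschetz numbers of finite covers is due to Liu \cite{Liu23}, and it was adapted to free-by-cyclic groups in \cite{HK25}.

In Section~\ref{sec:main} we assemble the strata, prove Theorems~\ref{A} and~\ref{B}, and deduce Corollaries~\ref{D} and~\ref{E}. The model for Theorem~\ref{B} is Xu's theorem for Kleinian lattices \cite{Xu26}, whose proof also involves flows and Bass--Serre theory.

\subsection{Notation}
The following symbols are used throughout.
\begin{center}
\begin{tabular}{|c|l|}
\hline
$\Pi$ & The completion $\widehat B$, identified with $\widehat A$ from Section~\ref{sec:Alex} on\\
$\overline X$ & Closure of $X$ in $\Pi$\\
$\Pi_\ell$ & Stabiliser of the leaf $\ell\in\Pi/B$\\
$\hH(K)$ & Abelianisation modulo torsion of an open subgroup $K\le\Pi$\\
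$[g]$ & Class of $g\in K$ in $\hH(K)$\\
$H_A(K)$, $H_B(K)$ & Images of $K\cap A$ and $K\cap B$ in $\hH(K)$\\
$U(K)$ & The intersection $H_A(K)\cap H_B(K)$\\
$\doteq$ & Equality up to a unit\\
\hline
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:prelim}

\subsection{Virtually special groups}
Let $\mathcal S$ be the class of torsion-free hyperbolic groups which are virtually compact special. It contains the hyperbolic free-by-cyclic groups \cite{HaW15,Ago13}. Every $G\in\mathcal S$ has the following properties.
\begin{enumerate}[(S1)]
\item $G$ is conjugacy separable \cite{MZ16} and virtually RFRS \cite{Ago08}.
\item $G$ has a finite index subgroup $G^\circ$ such that each quasiconvex subgroup of $G^\circ$ is a retract of a finite index subgroup of $G$ \cite{HW08}.
\item Quasiconvex subgroups of $G$, and products of two of them, are separable \cite{HW08,Min06}. In particular, the closure in $\widehat G$ of a quasiconvex subgroup is its profinite completion.
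\item The closures of a malnormal family of quasiconvex subgroups form a malnormal family in $\widehat G$ \cite[Theorem~3.3]{WZ17}.
\end{enumerate}

\begin{lemma}\label{pingpong}
Let $G\in\mathcal S$ and $g\in G^\circ$, possibly trivial. Let $C_i=\langle c_i\rangle$, for $1\le i\le m$, be maximal cyclic subgroups such that $g^kC_ig^{-k}=C_j$ only if $i=j$ and $g^k=1$. Then there are $n\ge1$ and a finite index subgroup $G'$ containing $g,c_1^n,\dots,c_m^n$ such that $c_1^n,\dots,c_m^n$ are linearly independent in $H_1(G';\Q)$.
\end{lemma}

\begin{proof}
Distinct subgroups $g^kC_jg^{-k}$ have disjoint pairs of endpoints in $\partial G$. These endpoints accumulate only at the endpoints of $g$, which are not endpoints of any $C_i$. Hence the Gromov products $(c_i^r\cdot g^k)$, and the products $(c_i^r\cdot g^kc_j^s)$ with $(j,g^k)\ne(i,1)$, are uniformly bounded. By the local-to-global principle, for large $n$ the reduced words of $\langle g\rangle*\langle c_1^n\rangle*\dots*\langle c_m^n\rangle$ label uniform quasigeodesics. So this free product embeds as a quasiconvex subgroup. Choose $n$ with all $c_i^n\in G^\circ$ and apply (S2).
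\end{proof}

\subsection{Leaves}
Let $B\in\mathcal S$ and $\Pi=\widehat B$. A \emph{leaf} is a coset $\ell=xB$ in $\Pi/B$. Its stabiliser is $\Pi_\ell=xBx^{-1}$.

An open subgroup $K\le\Pi$ acts transitively on the leaves, because $KB=\Pi$. So an element of $K$ which fixes a leaf is conjugate in $K$ into $K\cap B$. Therefore
\begin{equation}\label{integral}
g\in K\text{ fixes a leaf}\quad\Longrightarrow\quad[g]\in H_B(K).
\end{equation}
Here $H_B(K)$ is a finitely generated free abelian group with completion $\hH(K)$. We often use that $\hZ/\Z$ is torsion-free. For instance, if $h$ and $\mu h$ are non-zero elements of $H_B(K)$ with $\mu\in\hZ^\times$, then $\mu=\pm1$.

\begin{lemma}\label{leaves}
Let $g\in\Pi$ be a non-trivial element fixing a leaf $\ell$, and let $Z$ be its centraliser in $\Pi$.
\begin{enumerate}
\item $Z\cong\hZ$ is malnormal, and $Z\cap\Pi_\ell$ is a dense cyclic subgroup of $Z$. Every root of $g$ fixes $\ell$.
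\item The leaves fixed by $g$ form the orbit $\cl g\,\ell$.
\item If $h$ fixes $\ell$ and does not commute with $g$, then $\ell$ is the only leaf fixed by both.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\ell=B$. Let $C_g$ be the maximal cyclic subgroup of $B$ containing $g$. By (S3) and (S4), its closure is a malnormal copy of $\hZ$ meeting $B$ in $C_g$. So $Z=\overline{C_g}$, and (1) follows.

If $g$ fixes $xB$, then $x^{-1}gx\in B$. By (S1) this element is conjugate to $g$ in $B$, so $x\in ZB=\cl gB$. This gives (2).

For (3), suppose that $zB=z'B$ with $z\in\overline{C_g}$ and $z'\in\overline{C_h}$. By (S3), $z^{-1}z'=cc'$ with $c\in C_g$ and $c'\in C_h$. Then $zc=z'c'^{-1}$ lies in $\overline{C_g}\cap\overline{C_h}$, which is trivial by (1). So $z\in B$.
\end{proof}

\begin{defn}
A non-trivial element $s\in\Pi$ is \emph{visible} if $\cl s=\cl{s'}$ for some element $s'$ which fixes a leaf.
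\end{defn}

The element $s'$ is unique up to inversion. Indeed, by (S2) some power of $s'$ has non-zero class in some $\hH(K)$, and we may apply \eqref{integral} and the remark following it.

By Lemma~\ref{leaves}(1), a visible element has the same abelian centraliser as each of its non-trivial powers. Also, if $s^n$ is visible then so is $s$, because $\cl s$ is then open in this centraliser.

\subsection{Profinite multitwists}\label{sec:twists}
Let a finitely generated residually finite group $A$ act without inversions on a tree with cyclic edge stabilisers $A_e$, and fix a vertex $v_0$. For each oriented edge $e$ choose $z_e\in\overline{A_e}\le\widehat A$, so that $z_{\bar e}=z_e^{-1}$ and $z_{ge}=gz_eg^{-1}$. The formula
\begin{equation}\label{twist}
\tau(g)=z_{e_1}\cdots z_{e_n}\,g,\qquad\text{where }[v_0,gv_0]=e_1\cdots e_n,
\end{equation}
defines a homomorphism $A\to\widehat A$.

Only finitely many orbits of edges occur in these paths. So, after choosing generators of their stabilisers, $\tau=\tau_\nu$ depends continuously on a parameter $\nu\in\hZ^m$. For $\nu\in\Z^m$ it is the usual product of commuting Dehn twists, and $\nu\mapsto\tau_\nu$ is a homomorphism $\Z^m\to\Aut(A)$. This extends to a continuous homomorphism from $\hZ^m$ to the profinite group $\Aut(\widehat A)$. Thus every $\tau_\nu$ extends to an automorphism of $\widehat A$, which we call a \emph{profinite multitwist}.

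\section{Semigroups of visible elements}\label{sec:semigroups}

In this section $B\in\mathcal S$ and $\Pi=\widehat B$. Theorem~\ref{C} says that a non-commutative semigroup of visible elements fixes a leaf.

\subsection{Profinite trees}

\begin{lemma}\label{trees}
There are a finite index subgroup $B_0\le B$ and finitely many $B_0$-trees, each without inversions, with one orbit of edges, and with malnormal quasiconvex edge stabilisers, such that every non-trivial element of $B_0$ is loxodromic in at least one of them.
\end{lemma}

\begin{proof}
Let $B_1\le B$ have finite index and be the fundamental group of a compact special cube complex. Each hyperplane stabiliser is quasiconvex and separable, so it is malnormal in a finite index subgroup of $B_1$ \cite[Theorem~9.3]{HrW09}. Choose such a subgroup for each orbit of hyperplanes, and let $B_0$ be a finite index normal subgroup of $B_1$ contained in all of them.

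Each $B_0$-orbit of hyperplanes in the universal cover consists of disjoint two-sided hyperplanes, and we take its dual tree. An element which is elliptic in all these trees has bounded orbits in the universal cover, so it is trivial.
\end{proof}

Fix one of these trees $T$ and put $\Pi_0=\overline{B_0}$. The vertex stabilisers of $T$ are quasiconvex because the edge stabilisers are. By (S3), $T$ embeds in the standard profinite tree $\hT=\varprojlim N\backslash T$, where $N$ runs over the finite index normal subgroups of $B_0$ \cite[Chapter~6]{Rib17}. The group $\Pi_0$ acts on $\hT$ with quotient $B_0\backslash T$, and the stabiliser of a cell of $T$ is the closure of its stabiliser in $B_0$. By (S4), no non-trivial element fixes two edges of $\hT$.

A \emph{subtree} of $\hT$ is a non-empty closed subgraph which is connected in the profinite sense. If two subtrees meet, then their union and their intersection are subtrees \cite[Section~2.4]{Rib17}. A \emph{path component} of $\hT$ is a maximal subgraph connected by finite edge paths. It is an ordinary tree, and it meets every subtree in a convex set.

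For a leaf $\ell=xB$ with $x\in\Pi_0$, put $T_\ell=xT$.

\begin{lemma}\label{twoedges}
If $T_\ell$ and $T_{\ell'}$ share two edges, then $\ell=\ell'$.
\end{lemma}

\begin{proof}
Suppose that $x\in\Pi_0$ maps distinct edges $e_1,e_2$ of $T$ into $T$. Let $W_i$ be the stabiliser of $e_i$ in $B_0$. Then $x\in b_1\overline{W_1}\cap b_2\overline{W_2}$ for some $b_i\in B_0$. By (S3) we have $b_1^{-1}b_2\in W_1W_2$, so there is $b\in b_1W_1\cap b_2W_2$. Now $b^{-1}x$ fixes $e_1$ and $e_2$, so $x=b\in B_0$.
\end{proof}

Let $s\in\Pi_0$ be visible and put $P_s=\cl s$. Call $s$ \emph{loxodromic} if $s'$ is loxodromic in the trees $T_\ell$ with $\ell$ fixed by $s'$. The translation axes of $s'$ in these trees are the \emph{axes} of $s$.

By Lemma~\ref{leaves}(2), the axes form one $P_s$-orbit. Their union $D_s$ is the closure of any one of them, so it is a subtree, and $P_s\backslash D_s$ is finite. A path component contains at most one axis of $s$, since a loxodromic isometry of a tree has only one axis. By Lemma~\ref{twoedges},
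\begin{equation}\label{axisleaf}
\text{if $s$ preserves its axis in $T_\ell$, then $s$ fixes $\ell$.}
\end{equation}

For an open subgroup $V\le\Pi_0$, the graph $Y_V=V\backslash\hT$ is finite. The natural map from $T$ to the universal cover of $Y_V$ extends to the completions. So a base vertex $v\in\hT$ determines a continuous homomorphism $\rho_V\colon V\to\widehat{\pi_1Y_V}$ which kills all vertex stabilisers. If a finite path joins $v$ to $gv$, then $\rho_V(g)$ is the class of its image.

Let
\[z_V\colon V\to H_1(Y_V;\Q_2)\]
be the induced homomorphism. It is independent of $v$ and compatible with inclusions of open subgroups. Let $s\in V$ be visible. If $s$ is not loxodromic, then $z_V(s)=0$. Otherwise $z_V(s)$ is a non-zero scalar multiple of the cycle traced out by a fundamental segment of an axis.

\begin{lemma}\label{independent}
Let $u_1,u_2,u_3\in\Pi_0$ be visible, loxodromic and pairwise non-commuting. Then there are an open normal subgroup $N\le\Pi_0$ and $n\ge1$ such that the $u_i^n$ lie in $N$ and the $z_N(u_i^n)$ are linearly independent.
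\end{lemma}

\begin{proof}
Suppose that an axis of $u_i$ has infinite intersection with $D_{u_j}$, where $j\ne i$. Then it shares a ray with an axis of $u_j$. Suitable non-trivial powers of $u_i'$ and $u_j'$ agree on two edges, and so are equal. This forces $u_i$ and $u_j$ to commute, a contradiction.

So $D_{u_i}$ has an edge $e_i$ lying in neither of the other two subtrees. Fix a $\Pi_0$-invariant orientation of $\hT$. The edges of $D_{u_i}$ along which $u_i'$ translates in the opposite sense to $e_i$ form a closed set. Choose $N$ so small that $Ne_i$ misses this set, and misses $D_{u_j}$ for $j\ne i$. Let $n=[\Pi_0:N]$. Then the edge $Ne_i$ has non-zero coefficient in $z_N(u_j^n)$ exactly when $i=j$.
\end{proof}

\subsection{Triples}

\begin{prop}\label{triple}
Let $N\le\Pi_0$ be open and let $a,b,c\in N$. Suppose that $a,b,c,ab,bc,ca$ are visible, and that $z_N(a),z_N(b),z_N(c)$ are linearly independent.
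\begin{enumerate}
\item The group $P=\cl{a,b,c}$ is free profinite on $a,b,c$, and it acts freely on $\hT$.
\item Exactly one path component $T(a,b)$ contains both an axis of $a$ and an axis of $b$. It also contains an axis of $c$.
\end{enumerate}
\end{prop}

\begin{proof}
All six elements are loxodromic, since $z_N$ does not vanish on them. Put $P_{a,b}=\cl{a,b}$, and similarly for the other pairs.

\emph{Step 1: a finite connected subgraph.} The images $O_a,O_b,O_{ab}$ of $D_a,D_b,D_{ab}$ in $P_{a,b}\backslash\hT$ are finite connected graphs. Their union embeds in $Y_V$ for every small enough open $V$ with $P_{a,b}\le V\le N$. We have $z_V(ab)=z_V(a)+z_V(b)$. The summands are non-zero and are supported on $O_a$ and $O_b$. So if $O_a$ and $O_b$ are disjoint, then $O_{ab}$ meets both.

In either case, $O_a\cup O_b$ lies in a finite connected subgraph $Y_{a,b}$ of $P_{a,b}\backslash\hT$. Define $Y_{b,c}$ and $Y_{c,a}$ in the same way. The union of their three images is a finite connected subgraph of $P\backslash\hT$.

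\emph{Step 2: freeness.} Let $(P',Y)$ be any of the four pairs just constructed, and let $k\in\{2,3\}$ be the number of given generators of $P'$. Choose an open $V$ with $P'\le V\le N$ such that $Y$ embeds in $Y_V$. Then $Y$ supports $k$ independent cycles, so $\pi_1Y$ has rank at least $k$.

Let $D$ be the preimage of $Y$ in $\hT$. Take a base vertex $v\in D$, let $D_0$ be the part of $D$ reached from $v$ by finite paths in $D$, and let $P_0$ be the stabiliser of $D_0$ in $P'$. Compose $\rho_V$ with a retraction onto the free factor $\widehat{\pi_1Y}$. This gives a map $r\colon P'\to\widehat{\pi_1Y}$. Every loop in $Y$ lifts to a path from $v$ to $gv$ with $g\in P_0$, so $r(P_0)$ is dense.

Since $P'$ is $k$-generated and $\widehat F_k$ is Hopfian, $r$ is an isomorphism and $P'$ is free on the given generators. As $r$ kills stabilisers, $P'$ acts freely. This proves (1). Moreover $P_0$ is dense in $P'$, so $D=P'D_0$ is the closure of $D_0$. Hence $D$ is a subtree.

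\emph{Step 3: existence.} Let $D_{a,b},D_{b,c},D_{c,a}$ be the subtrees from Step 2. They meet pairwise, since for example $D_a\subseteq D_{a,b}\cap D_{c,a}$. Thus $D_{a,b}\cap(D_{b,c}\cup D_{c,a})$ is connected. It is the union of two non-empty closed subgraphs, which must therefore meet. So there is a vertex
\[x\in D_{a,b}\cap D_{b,c}\cap D_{c,a}.\]

By (1), the action of $P$ is free and $P_{a,b}\cap P_{c,a}=P_a$. Hence the natural map
\[P_a\backslash(D_{a,b}\cap D_{c,a})\to Y_{a,b}\times Y_{c,a}\]
is injective. Its domain is thus a finite connected graph containing $P_a\backslash D_a$. Lifting a path, we see that a finite path joins $x$ to $D_a$. The same holds for $D_b$ and $D_c$. So the path component of $x$ contains axes of $a$, $b$ and $c$.

\emph{Step 4: uniqueness.} The set $D_a\cap D_b$ is finite, because it injects into $(P_a\backslash D_a)\times(P_b\backslash D_b)$. Suppose that, for $i=0,1$, a path component $T_i$ contains a finite path $\gamma_i$ from $D_a$ to $D_b$. The subtrees $D_a\cup\gamma_0$ and $D_b\cup\gamma_1$ have finite intersection. This intersection is connected, and it contains an endpoint of $\gamma_0$ and an endpoint of $\gamma_1$. Hence $T_0=T_1$.
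\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $g,h\in S$ be non-commuting. Centralisers of visible elements are abelian and malnormal, so the elements $g^kh$ with $k\ge1$ are pairwise non-commuting. Each has a power in $\Pi_0$, and this power is loxodromic for one of the trees of Lemma~\ref{trees}. Some tree $T$ therefore serves for three of them.

By Lemma~\ref{independent}, there is an open subgroup $N$ such that $S\cap N$ contains an \emph{independent triple}, meaning three elements whose images under $z_N$ are linearly independent. Proposition~\ref{triple} applies to every independent triple in $S\cap N$.

We claim that every such triple $a,b,c$ fixes a leaf. Put $T_0=T(a,b)=T(a,c)=T(b,c)$. The triples $(a,ab,c)$ and $(a,ba,c)$ are independent, so
\[T(a,ab)=T(a,c)=T(a,ba).\]
Conjugation by $a$ fixes $a$ and sends $ba$ to $ab$, so $aT(a,ba)=T(a,ab)$. Hence $aT_0=T_0$. By symmetry, $b$ and $c$ also preserve $T_0$.

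In particular, $a$ preserves its axis $L_a\subseteq T_0$. By \eqref{axisleaf}, it fixes the leaf $\ell$ with $L_a\subseteq T_\ell$. For $n\ge1$ the triple $(a,a^nb,c)$ is independent. So in the same way $a^nb$ has an axis $L_n\subseteq T_0$, and it fixes the leaf $\ell_n$ with $L_n\subseteq T_{\ell_n}$.

The free group $\langle a,b\rangle$ acts freely on the ordinary tree $T_0$, and $L_a$ and $L_n$ are the translation axes of $a$ and $a^nb$. The overlap of these lines tends to infinity with $n$. By Lemma~\ref{twoedges}, $\ell_n=\ell$ for large $n$, so $b$ fixes $\ell$. The same argument applies to $c$, and the claim follows.

Now fix an independent triple $a,b,c$ and its leaf $\ell$. Let $s\in S\cap N$. If $z_N(s)\ne0$, then $s$ forms an independent triple with two of $a,b,c$. The leaf fixed by this new triple is $\ell$, by Lemma~\ref{leaves}(3). If $z_N(s)=0$, apply this to $sa$. So $S\cap N$ fixes $\ell$.

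Finally, let $s\in S$ be arbitrary. Replacing $N$ by its normal core $N'$ in $\Pi$, choose $n\ge2$ with $s^n,a^n,b^n\in N'$. Then $s^n$, $sa^ns^{n-1}$ and $sb^ns^{n-1}$ lie in $S\cap N$, and so fix $\ell$. Hence $a^n$ and $b^n$ fix $s^{-1}\ell$. Lemma~\ref{leaves}(3) gives $s\ell=\ell$.
\end{proof}

\section{Profinite invariance of Alexander polynomials}\label{sec:Alex}

In this section $A$ and $B$ are arbitrary free-by-cyclic groups, regarded as dense subgroups of a common completion $\Pi$. Fix an open subgroup $K$ such that $\hH=\hH(K)$ has rank $d\ge2$. Abbreviate $H_A(K)$, $H_B(K)$, $U(K)$ to $H_A$, $H_B$, $U$. We write these groups multiplicatively inside group rings. The subgroup $U$ is a direct summand of both $H_A$ and $H_B$, since $\hH/H_A$ and $\hH/H_B$ are torsion-free.

Let $\Delta_A\in\Z[H_A]$ and $\Delta_B\in\Z[H_B]$ be the multivariable Alexander polynomials of $K\cap A$ and $K\cap B$. They are non-zero because the groups fibre. Let $\kappa_n$ be the $n$th cyclotomic polynomial, normalised to have constant term $1$.

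\begin{thm}\label{factor}
There are $D\in\Q[U]$, integers $n_i\ge1$, and primitive elements $a_i\in H_A$ and $b_i\in H_B$ with $\cl{a_i}=\cl{b_i}$, such that
\[\Delta_A\doteq D\prod_i\kappa_{n_i}(a_i)\ \text{ in }\Q[H_A],\qquad \Delta_B\doteq D\prod_i\kappa_{n_i}(b_i)\ \text{ in }\Q[H_B].\]
\end{thm}

\subsection{Germs at \texorpdfstring{$p$}{p}-adic characters}
Identify $\hH$ with $\hZ^d$. For a prime $p$, let $h_p\in\Z_p^d$ be the $p$-component of $h\in\hH$. The map $h\mapsto h_p$ is injective on $H_A$ and on $H_B$.

A \emph{$p$-adic character} is a continuous homomorphism $\chi$ from $\hH$ to the units of the ring of integers $\mathcal O$ of a finite extension of $\Q_p$. Every homomorphism $H_A\to\overline{\Z}_p^\times$ extends uniquely to one. The \emph{germ} of $P=\sum c_hh$ at $\chi$ is the formal series
\[P(\chi e^z)=\sum c_h\,\chi(h)\,e^{\langle h_p,z\rangle}\in\overline\Q_p[[z_1,\dots,z_d]].\]

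\begin{lemma}\label{germs}
At every $p$-adic character, the germs of $\Delta_A$ and $\Delta_B$ are associates.
\end{lemma}

\begin{proof}
The mapping torus presentation of $K\cap A$ has deficiency one. By the fundamental formula of Fox calculus, the first elementary ideal of its Alexander matrix is $\Delta_AI_A$, where $I_A$ is the augmentation ideal of $\Z[H_A]$.

Let $R$ be a finite commutative ring with a continuous character $\hH\to R^\times$. Over $R$, the Alexander matrix presents the module which represents the functor $M\mapsto\operatorname{Der}(K\cap A,M)$ on finite $R$-modules. These derivations are exactly the restrictions of continuous derivations of $K$. So the module depends only on $K$, and $\Delta_AI_A$ and $\Delta_BI_B$ generate the same ideal of $R$.

Passing to a limit, the same holds for $R=\mathcal O[[t_1,\dots,t_d]]$ with the character $h\mapsto\chi(h)\prod_i(1+t_i)^{h_{p,i}}$. Now substitute $t_i=e^{z_i}-1$. Each of $I_A$ and $I_B$ then generates either the unit ideal or the maximal ideal of $\overline\Q_p[[z]]$. Since $d\ge2$, taking greatest common divisors proves the lemma.
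\end{proof}

We use the following two results.

\begin{thm}[Ax {\cite{Ax71}}]\label{Ax}
Let $E$ be a field of characteristic zero. Let $y_1,\dots,y_r\in E[[s_1,\dots,s_m]]$ have no constant term and be linearly independent over $\Q$. Then $E(y_1,\dots,y_r,e^{y_1},\dots,e^{y_r})$ has transcendence degree at least $r+\operatorname{rank}(\partial y_i/\partial s_j)$ over $E$.
\end{thm}

\begin{thm}[Kummer theory, see {\cite{PS19}}]\label{Kummer}
Let $L$ be a number field and let $\Lambda\le L^\times$ be finitely generated and torsion-free. Let $\boldsymbol\mu_n$ denote the $n$th roots of unity. The Galois group of $L(\boldsymbol\mu_n,\Lambda^{1/n})$ over $L(\boldsymbol\mu_n)$ embeds in $\Hom(\Lambda/\Lambda^n,\boldsymbol\mu_n)$ with index bounded independently of $n$.
\end{thm}

\subsection{Matching the factors}

\begin{proof}[Proof of Theorem~\ref{factor}]
Choose a number field $L$ over which $\Delta_A$ and $\Delta_B$ split into absolutely irreducible factors. We cancel these factors in pairs. Each cancellation preserves the conclusion of Lemma~\ref{germs}, for every $p$ and every embedding $L\to\overline\Q_p$. The roles of $A$ and $B$ are symmetric throughout.

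For a factor $P$ of $\Delta_A$, let $H_P$ be the smallest direct summand of $H_A$ which contains the support of a monomial multiple of $P$. We normalise so that $P\in L[H_P]$. By minimality, the zero set of $P$ in the torus with character group $H_P$ has finite stabiliser. Use the same notation for factors of $\Delta_B$.

\medskip
\emph{Case 1: $H_P$ has rank at least two.} We show that $H_P\le U$ and that $P$ divides $\Delta_B$.

Fix a large prime $p$ and an embedding of $L$ in $E=\overline\Q_p$. By the Bertini--Noether theorem, we may assume that $P$ has integral coefficients and that its reduction is absolutely irreducible with the same support. Let $\mathcal V$ be the smooth locus of the zero set of this reduction in $\Hom(H_A,\overline\F_p^\times)$. By Hensel's lemma, each point of $\mathcal V$ lifts to a $p$-adic character $\chi$ which is a smooth zero of $P$.

Fix such a $\chi$. The germ of $P$ defines a smooth formal hypersurface $\mathcal Z$, with coordinate ring $E[[s_1,\dots,s_{d-1}]]$.

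No non-zero linear form $\lambda$ vanishes on $\mathcal Z$. Otherwise $\mathcal Z$ is the hyperplane $\lambda=0$. By linear independence of exponentials, the terms of $P(\chi e^z)$ then cancel within each class of exponents modulo $E\lambda$. So $\lambda$ is proportional to $a_p$ for a primitive $a\in H_A$, and $a-\chi(a)$ divides $P$. This contradicts the assumption of Case 1.

Let $M=(H_A)_p+(H_B)_p\le\Z_p^d$, a free abelian group with basis $m_1,\dots,m_r$. The functions $y_i=\langle m_i,z\rangle$ on $\mathcal Z$ are linearly independent over $\Q$. They have Jacobian rank $d-1$, and they span an $E$-space of dimension $d$. By Theorem~\ref{Ax}, the $e^{y_i}$ generate a field of transcendence degree at least $(r+d-1)-d=r-1$.

Consequently the kernel of the map $E[M]\to E[[s]]$ given by $m_i\mapsto e^{y_i}$ is a prime ideal of height at most one. It contains the non-zero element $P_\chi=\sum c_h\chi(h)h_p$, where $P=\sum c_hh$. So it defines an irreducible hypersurface $\mathcal W$ in the torus $\Hom(M,E^\times)$. By Lemma~\ref{germs}, the kernel also contains $P'_\chi$ for some irreducible factor $P'$ of $\Delta_B$. Thus $\mathcal W$ is a component of the zero sets of both $P_\chi$ and $P'_\chi$.

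Comparing the identity components of stabilisers, we see that $(H_P)_p$ and $(H_{P'})_p$ span the same rational subspace of $M\otimes\Q$. Hence
\[H_0=\{h\in H_P: h_p\in(H_B)_p\}\]
has finite index in $H_P$. Define $j\colon H_0\to H_B$ by $j(h)_p=h_p$, and put $\delta(h)=j(h)-h\in\hH$. Then $j(H_0)$ has finite index in $H_{P'}$. Note that $H_0$, $j$ and $\delta$ do not depend on $\chi$.

Let $\mathcal W_P$ and $\mathcal W_{P'}$ be the images in $\Hom(H_0,E^\times)$ of the zero sets of $P$ and $P'$, the second taken using $j$. They are irreducible hypersurfaces with finite stabilisers. The closure of the image of $\mathcal W$ equals both $(\chi|_{H_0})^{-1}\mathcal W_P$ and $(\chi\circ j)^{-1}\mathcal W_{P'}$. Therefore
\begin{equation}\label{translate}
\mathcal W_{P'}=(\chi\circ\delta)\,\mathcal W_P.
\end{equation}
There are finitely many choices of $P'$. So $\chi\circ\delta$ takes only finitely many values as $\chi$ varies.

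Now reduce modulo $p$. We find that the homomorphism $\bar\chi\mapsto\bar\chi\circ\delta$, defined on $\Hom(H_A,\overline\F_p^\times)$, takes finitely many values on $\mathcal V$. The closure of $\mathcal V$ is an irreducible hypersurface which is not a coset of a subtorus. So $\mathcal V\mathcal V^{-1}$ contains a dense open set, and $(\mathcal V\mathcal V^{-1})^2$ is the whole torus. The homomorphism therefore has finite image. Its domain is divisible, so it is trivial.

It follows that $\delta(h)_q=0$ for all primes $q\ne p$, while $\delta(h)_p=0$ by definition. Thus $\delta=0$ and $H_0\le H_B$. Since $\hH/H_B$ is torsion-free, $H_P\le U$. Hence $H_0=H_P=H_{P'}$, and \eqref{translate} gives $P'\doteq P$. Cancel $P$ from both polynomials.

\medskip
After repeating Case 1 on both sides, the remaining factors have the form $a-\alpha$ and $b-\beta$. Here $a\in H_A$ and $b\in H_B$ are primitive, and $\alpha,\beta\in L^\times$.

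Fix a factor $a-\alpha$, and an embedding $L\to\overline\Q_p$ under which $\alpha$ is a unit. The characters with $\chi(a)=\alpha$ form a coset of the divisible group $X=\Hom(H_A/\langle a\rangle,\overline\Z_p^\times)$. By Lemma~\ref{germs}, this coset is covered by the finitely many cosets $\{\chi:\chi(b)=\beta\}$.

By Neumann's lemma \cite{Neu54}, one of them meets it in a coset of a finite index subgroup of $X$. By divisibility that subgroup is $X$. Since $X$ contains all finite order characters of $\hH/\cl a$, we get $b=a^\mu$ for some $\mu\in\hZ$. This $\mu$ is a unit because $b$ is primitive. Moreover $\beta=\alpha^\mu$ in $\overline\Q_p$.

The element $b$ is determined by $a$ up to inversion. Fix it, and let $b-\beta_1,\dots,b-\beta_k$ be the factors of $\Delta_B$ in this direction. We have shown that, for all but finitely many primes of $L$,
\begin{equation}\label{local}
\alpha^\mu=\beta_i\text{ in the completion of $L$, for some $i$ depending on the prime.}
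\end{equation}

\emph{Case 2: $\alpha$ is not a root of unity.} Let $w$ be the number of roots of unity in $L$. Put $\Lambda=\langle\alpha^w,\beta_1^w,\dots,\beta_k^w\rangle$, which is torsion-free, and put $x_i=\alpha^{w\mu}\beta_i^{-w}\in\widehat\Lambda$.

Suppose that no $x_i$ is trivial. Let $c$ be the bound in Theorem~\ref{Kummer}, and choose $n$ so that every $x_i$ has order greater than $ck$ in $\Lambda/\Lambda^n$. By counting, some element of the Galois group pairs non-trivially with every $x_i$. By the Chebotarev density theorem, there are infinitely many primes of $L(\boldsymbol\mu_n)$ modulo which no $x_i$ is an $n$th power. This contradicts \eqref{local}.

So $\alpha^{w\mu}\in\Lambda$. Since $\alpha^w\ne1$, the unit $\mu$ is rational, and hence $\mu=\pm1$. Thus $a\in U$, and $a-\alpha$ divides $\Delta_B$ by \eqref{local}. Cancel it.

\medskip
\emph{Case 3: $\alpha$ is a root of unity.} By \eqref{local}, $b-\alpha^\mu$ divides $\Delta_B$, and $\alpha^\mu$ has the same order as $\alpha$. The germs of $a-\alpha$ and $b-\alpha^\mu$ are associates at every character. Cancel this pair.

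\medskip
Let $D$ be the product of the factors cancelled in Cases 1 and 2. On each side, the factors from Case 3 form a Galois invariant collection, so their product is a product of cyclotomic polynomials. Case 3 matches their orders and multiplicities. Thus $D$ is rational up to a scalar, and the theorem follows.
\end{proof}

\section{Profinite invariance of periodic orbits}\label{sec:orbits}

\subsection{Indices and zeta functions}\label{sec:indices}
Let $G=F\rtimes\langle t\rangle$ be a hyperbolic free-by-cyclic group, with character $\varphi\colon G\to\Z$. Let $f\colon\Gamma\to\Gamma$ be a topological representative of the monodromy. The lifts of the powers of $f$ define an action of the monoid $\{g:\varphi(g)\ge0\}$ on the universal cover $\widetilde\Gamma$.

For a cell $c$ of $\widetilde\Gamma$, let $\langle gc,c\rangle$ be the coefficient of $c$ in the chain $g_*c$. When $\varphi(g)>0$, put
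\[\ind(g)=\sum_c(-1)^{\dim c}\langle gc,c\rangle.\]

Choose a lift of each cell of $\Gamma$. Let $\Sigma$ be the finite set of elements $g$ with $\varphi(g)=1$ which map some chosen lift over some chosen lift. If $\langle gc,c\rangle\ne0$, then $g$ is $F$-conjugate to a product of $\varphi(g)$ elements of $\Sigma$. By hyperbolicity, $g$ centralises no non-trivial element of $F$. It follows that the sum is finite. It also follows that, for each value of $\varphi$, only finitely many $F$-conjugacy classes have non-zero index.

The number $\ind(g)$ is the index of the fixed point class labelled by $g$. It is independent of $f$ and invariant under conjugation in $G$ \cite{Jia96}. It is unchanged on passing to a finite index subgroup containing $g$.

Let $H$ be the free abelianisation of $G$, and define
\begin{equation}\label{zeta}
\zeta_G=\exp\sum_g\frac{\ind(g)}{\varphi(g)}[g],
\end{equation}
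where $g$ runs over the $F$-conjugacy classes with $\varphi(g)>0$. Let $M_i$ be the matrix over $\Z[H]$ which records the action of the coset $Ft$ on the chosen $i$-cells. Taking traces of powers gives
\[\zeta_G=\det(I-M_1)/\det(I-M_0),\]
which is the Reidemeister torsion of the mapping torus \cite{Jia96}. Take $\Gamma$ to be a rose and compare with the Alexander matrix. This shows that, when $b_1(G)\ge2$, the series $\zeta_G$ is a Laurent polynomial. It equals the Alexander polynomial up to a unit and the involution $h\mapsto h^{-1}$.

For a finite index subgroup of $G$, or a rational fibred character, we first rescale the character to have image $\Z$.

\subsection{Essential orbits are visible}
From now on, $A$ and $B$ are hyperbolic free-by-cyclic groups with common completion $\Pi$, and $\varphi_A$ is the given character of $A$. Leaves and visibility always refer to $B$.

We do not know in advance that $A$ and $B$ have a common fibration. The following theorem provides a substitute.

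\begin{thm}[Kielak {\cite[Theorems~5.2 and~5.3]{Kie20}}]\label{Kielak}
Let $G$ be an infinite finitely generated RFRS group with $b_1^{(2)}(G)=0$. Then $G$ has a finite index subgroup $G'$ such that the restriction to $G'$ of every class in $H^1(G;\mathbb R)$ is a limit of non-zero rational classes with finitely generated kernel.
\end{thm}

Free-by-cyclic groups have $b_1^{(2)}=0$ \cite{Luc94}. For them, the kernels in Theorem~\ref{Kielak} are finitely presented \cite{FH99}, and hence free \cite{Bie76}.

\begin{prop}\label{essential}
There is an open subgroup $K_0\le\Pi$ such that every $g\in K_0\cap A$ with $\varphi_A(g)>0$ and $\ind(g)\ne0$ is visible.
\end{prop}

\begin{proof}
\emph{Step 1: compatible characters.} By (S1) and (S2), choose an open $K_1$ such that $K_1\cap B$ is RFRS with $b_1\ge2$. Choose a rational character $\varphi_1$ of $K_1\cap B$ which agrees with $\varphi_A$ on $U(K_1)$. For $K'\le K$, the natural map sends $U(K')$ into $U(K)$. So such agreements persist in open subgroups.

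By Theorem~\ref{Kielak}, there is an open $K_0\le K_1$ such that $\varphi_1$ is a limit of rational fibred characters $\varphi_B$ of $K_0\cap B$. Take $\varphi_B$ close to $\varphi_1$. Then there is a rational character $\psi$ of $K_0\cap A$, close to $\varphi_A$, which agrees with $\varphi_B$ on $U(K_0)$.

We may assume that $\psi$ is positive on the finite set $\Sigma$ associated to $K_0\cap A$. Then, for some $\epsilon>0$, we have $\psi\ge\epsilon\varphi_A$ on all elements of $K_0\cap A$ with non-zero index.

\emph{Step 2: comparing zeta functions.} Let $K\le K_0$ be open. Let $\zeta_A$ and $\zeta_B$ be the zeta functions of $(K\cap A,\varphi_A)$ and $(K\cap B,\varphi_B)$. By Step 1, the series \eqref{zeta} for $\zeta_A$ also converges in the completion of $\Q[H_A(K)]$ in the direction $\psi$. So $\zeta_A$ has constant term $1$, and $\psi$ is positive on its other monomials. The same holds for $\zeta_B$ and $\varphi_B$.

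Lowest parts are multiplicative. Hence each factor of $\zeta_A$ has a unique $\psi$-lowest term, and similarly for $\zeta_B$ and $\varphi_B$. Normalise these terms to be $1$. Since $\psi=\varphi_B$ on $U(K)$, Theorem~\ref{factor} gives exact equalities
\[\zeta_A=D\prod_i\kappa_{n_i}(a_i),\qquad\zeta_B=D\prod_i\kappa_{n_i}(b_i),\]
with the same $D\in\Q[U(K)]$. Here $\cl{a_i}=\cl{b_i}$, $\psi(a_i)>0$ and $\varphi_B(b_i)>0$.

Now take logarithms. If a class $h$ occurs in $\log\zeta_A$, then it lies in $U(K)$ or is a multiple of some $a_i$. So there is a unique $h'\in H_B(K)$ with $\cl{h'}=\cl h$ and $\varphi_B(h')>0$. Comparing term by term, $h'$ occurs in $\log\zeta_B$ with the same coefficient.

\emph{Step 3: isolating one orbit.} Let $g$ be as in the statement. Put $K=\cl gN$, where $N$ runs over the open normal subgroups of $K_0$.

There are finitely many $A$-conjugacy classes of elements $g_1$ with $\varphi_A(g_1)=\varphi_A(g)$ and non-zero index. Suppose that one of these classes meets every such $K$. By compactness, $g_1$ is conjugate in $\Pi$ to some $g^\nu$. Applying $\varphi_A$ gives $\nu=1$, so $g_1$ is conjugate to $g$ in $A$ by (S1).

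So for small $N$, only $A$-conjugates of $g$ contribute to the coefficient of $[g]$ in $\log\zeta_A$. This coefficient is a positive multiple of $\ind(g)$, and so is non-zero.

By Step 2, there is $g'\in K\cap B$ with non-zero index such that $[g']$ and $[g]$ generate the same closed subgroup of $\hH(K)$. The same is then true in $\hH(K_0)$. This determines $\varphi_B(g')$ independently of $N$. So $g'$ lies in one of finitely many conjugacy classes of $K_0\cap B$.

By compactness again, one such $g'$ is conjugate in $K_0$ to some $g^\nu$. Comparing classes in $\hH(K_0)$ shows that $\nu$ is a unit. Hence $g$ is visible.
\end{proof}

\subsection{Exponentially growing strata}
Represent the monodromy of $A$ by a relative train track map $f\colon\Gamma\to\Gamma$ \cite[Theorem~5.12]{BH92}. Let $\mathcal H$ be an exponentially growing stratum, and let $\widetilde{\mathcal H}$ be its preimage in $\widetilde\Gamma$. Fix an edge $e$ of $\widetilde{\mathcal H}$.

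When $\varphi_A(g)>0$, the path $g(e)$ begins and ends with edges of $\widetilde{\mathcal H}$, and no edge of $\widetilde{\mathcal H}$ cancels when it is tightened \cite[Lemma~5.8]{BH92}. In particular, it crosses each edge of $\widetilde{\mathcal H}$ at most once. Define the semigroup
\[S_e=\{g\in A:\varphi_A(g)>0\text{ and }g(e)\text{ crosses }e\}.\]

\begin{prop}\label{stratum}
The subgroup $\langle S_e\rangle$ fixes a leaf.
\end{prop}

\begin{proof}
Let $S$ consist of those $g\in S_e$ for which $g(e)$ has edges of $\widetilde{\mathcal H}$ on both sides of $e$. This is an ideal of $S_e$.

By exponential growth, some power of $f$ maps the image of $e$ in $\Gamma$ over itself at least four times. The interior crossings give two distinct elements of $S$ with the same value of $\varphi_A$. They do not commute, since $\varphi_A$ is injective on their cyclic centralisers. So $S$ is a non-commutative semigroup, and $\langle S\rangle=\langle S_e\rangle$.

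By Theorem~\ref{C}, it suffices to show that every element of $S$ is visible. Roots of visible elements are visible, so we may pass to an even power lying in $K_0$. By Proposition~\ref{essential}, it is then enough to show that $\ind(g)\ne0$ whenever $g\in S$ and $g(e)$ crosses $e$ in the positive direction.

For a vertex $v$ of an edge $c$, put $o(v,c)=1$ if the geodesic $[v,gv]$ begins with $c$, and $o(v,c)=0$ otherwise. Then
\[\langle gv,v\rangle=1-\sum_{c\ni v}o(v,c),\qquad\langle gc,c\rangle=1-\sum_{v\in c}o(v,c).\]
Let $Y$ be a finite subtree containing every cell that contributes to $\ind(g)$. Summing over $Y$ gives
\begin{equation}\label{index}
\ind(g)=1-\#\{v\in Y:[v,gv]\text{ begins with an edge outside }Y\}.
\end{equation}

Write $e=[u,v]$. Since edges of $\widetilde{\mathcal H}$ do not cancel, each segment $[g^ku,g^kv]$ lies in the interior of the next, with the same orientation. Let $Y_0$ be a finite subtree containing $e$ and all contributing cells. Take $Y=Y_0\cup[g^ku,g^kv]$, with $k$ so large that $g^ku,g^kv\notin Y_0$. Both $g^ku$ and $g^kv$ are counted in \eqref{index}. Hence $\ind(g)\le-1$.
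\end{proof}

\section{Profinite rigidity for free-by-cyclic groups}\label{sec:main}

We keep the notation of Section~\ref{sec:orbits}. Different strata may fix different leaves, and we now describe how these leaves fit together.

\subsection{The forest of leaves}
Define a bipartite graph $\mathcal T$ as follows. Its vertices are the leaves, together with the maximal cyclic subgroups of $A$ which fix at least one leaf. A subgroup is joined to each leaf that it fixes. The group $A$ acts on $\mathcal T$, and the stabiliser of an edge $(C,\ell)$ is $C$.

By Lemma~\ref{leaves}(1), if a non-trivial element of $A$ fixes a leaf, then so does the maximal cyclic subgroup containing it.

\begin{prop}\label{forest}
The graph $\mathcal T$ is a forest. Each non-trivial element of $A$ preserves at most one of its components.
\end{prop}

\begin{proof}
Consider a path $\ell_0,C_1,\ell_1,\dots,C_m,\ell_m$ without backtracking, where $C_k=\langle c_k\rangle$. Suppose that $\ell_m=g\ell_0$, and let $K$ be an open subgroup containing $g$ and all $c_k^n$.

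By Lemma~\ref{leaves}(2), $\ell_k=(c_k^n)^{\nu_k}\ell_{k-1}$ for some $\nu_k\in\hZ$. Since $\ell_k\ne\ell_{k-1}$, we have $\nu_k\notin\Z$. The element $g^{-1}(c_m^n)^{\nu_m}\cdots(c_1^n)^{\nu_1}$ fixes $\ell_0$. So \eqref{integral} gives
\begin{equation}\label{chain}
[g]\equiv\sum_k\nu_k[c_k^n]\pmod{H_B(K)}.
\end{equation}
The classes $[c_k^n]$ lie in $H_B(K)$, again by \eqref{integral}. Note that a $\hZ$-linear combination of independent elements of $H_B(K)$ lies in $H_B(K)$ only if its coefficients are integers.

Suppose that $\mathcal T$ contains an embedded cycle, and take $g=1$. By Lemma~\ref{pingpong}, applied in $A$, we can choose $n$ and $K$ so that the $[c_k^n]$ are independent. Then \eqref{chain} forces $\nu_k\in\Z$, a contradiction. So $\mathcal T$ is a forest.

Now suppose that $g\ne1$ preserves two components. Passing to a power, assume $g\in A^\circ$. If $g$ fixes a vertex of a component, then that component contains the maximal cyclic subgroup containing $g$. So $g$ is loxodromic in at least one of the two components.

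In each component choose a path from a leaf $\ell_0$ to $g\ell_0$. Take a fundamental segment of the axis if $g$ is loxodromic there, and a constant path otherwise. The cyclic subgroups on these two paths lie in distinct free $\langle g\rangle$-orbits. So Lemma~\ref{pingpong} provides $n$ and $K\ni g$ for which all of their classes are independent.

Subtracting the two instances of \eqref{chain} forces every $\nu_k$ to be an integer. At least one of the paths is not constant, so this is a contradiction.
\end{proof}

\begin{prop}\label{component}
The group $A$ preserves a component of $\mathcal T$.
\end{prop}

\begin{proof}
Let $\Gamma_0\subseteq\Gamma_1\subseteq\dots\subseteq\Gamma_m=\Gamma$ be the maximal filtration of the relative train track map $f$, with all vertices included in $\Gamma_0$. Let $X_r$ be the mapping torus of $f|_{\Gamma_r}$, and let $\widetilde X_r$ be its preimage in the universal cover of $X_m$.

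The space $\widetilde X_r$ is a bi-infinite mapping telescope of forests. So each of its components $Z$ is contractible. The stabiliser $A_Z$ is the fundamental group of the mapping torus of the return map on a periodic component of $\Gamma_r$.

The fundamental group of that component is a free factor of the fibre. The return map sends it into itself, with image a free factor of the same rank, and so induces an automorphism. Hence $A_Z$ is cyclic or free-by-cyclic. In particular, it is finitely generated and is not a non-trivial free product.

We prove by induction on $r$ that every non-cyclic $A_Z$ preserves a component of $\mathcal T$. For $r=0$ all these groups are cyclic. The case $r=m$ is the proposition.

Let $r\ge1$. Cover $Z$ by two $A_Z$-invariant open sets, namely $Z\setminus\widetilde X_{r-1}$ and a regular neighbourhood of $Z\cap\widetilde X_{r-1}$. Form a graph with a vertex for each component of either set, and an edge for each component of their intersection. This graph is a tree, because $Z$ is simply connected, and $A_Z$ acts on it. There are two kinds of vertex stabiliser.

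Those of the first kind stabilise components of $\widetilde X_{r-1}$. If non-cyclic, they preserve a component of $\mathcal T$ by induction.

Those of the second kind stabilise components of $\widetilde X_r\setminus\widetilde X_{r-1}$. The space $X_r\setminus X_{r-1}$ consists of the open edges of the $r$th stratum and the open squares above them. It has the homotopy type of the transition graph of the stratum, which has a vertex for each edge $e$ and an arrow $e\to e'$ for each crossing of $e'$ by $f(e)$.

For a zero stratum the stabiliser is therefore trivial, and for a permutation stratum it is cyclic. For an exponentially growing stratum, the transition graph is strongly connected, so its fundamental group is generated by directed loops at a base vertex. These loops give exactly the elements of $S_e$, up to inversion. So the stabiliser is conjugate to $\langle S_e\rangle$, and it fixes a leaf by Proposition~\ref{stratum}.

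Thus every non-cyclic vertex stabiliser preserves a component of $\mathcal T$. This component is unique by Proposition~\ref{forest}. If $A_Z$ fixes a vertex, we are done.

Otherwise pass to the minimal subtree, in which all edge stabilisers are non-trivial. Some vertex stabiliser is non-cyclic. Indeed, if not, they would all lie in one maximal cyclic subgroup normalised by $A_Z$, and $A_Z$ would be cyclic.

Suppose that two vertices with non-cyclic stabilisers are joined by a path whose interior vertices have cyclic stabilisers. Then the two stabilisers share a non-trivial element. By Proposition~\ref{forest}, they preserve the same component of $\mathcal T$. It follows that all non-cyclic vertex stabilisers preserve the same component. This component is $A_Z$-invariant.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
By \cite[Theorem~C]{HK25}, $B$ is hyperbolic. Use $\Theta$ to identify the two completions with $\Pi$. Let $T$ be the $A$-invariant component of $\mathcal T$ given by Proposition~\ref{component}. It is a tree with infinite cyclic edge stabilisers.

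Assign a leaf $\lambda(v)$ to each vertex $v$ of $T$, equivariantly, as follows. A leaf is assigned to itself, and a cyclic subgroup is assigned one of the leaves that it fixes. By Lemma~\ref{leaves}(2), for each oriented edge $e$ from $u$ to $v$ we can choose $z_e\in\overline{A_e}$ with
\[z_e\lambda(v)=\lambda(u).\]
We can do so with $z_{\bar e}=z_e^{-1}$ and $z_{ge}=gz_eg^{-1}$, because $A_e$ commutes with $z_e$.

Take a leaf $v_0=xB$ in $T$ as base vertex. Let $\sigma$ be the profinite multitwist \eqref{twist} defined by the $z_e$. For $g\in A$ we have
\[\sigma(g)v_0=z_{e_1}\cdots z_{e_n}\lambda(gv_0)=\lambda(v_0)=v_0.\]
So $\theta=\ad_x^{-1}\circ\,\sigma|_A$ maps $A$ into $B$.

Since $\sigma$ is an automorphism of $\Pi$, the map $\theta$ is injective and has dense image. A free-by-cyclic subgroup of a free-by-cyclic group is separable \cite[Section~2.4]{HK25}. Hence $\theta(A)=B$. This proves Theorem~\ref{A}, and it gives $\Theta=\ad_x\circ\,\widehat\theta\circ\tau$ with $\tau=\sigma^{-1}$.

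Inner automorphisms of $\widehat A$ and profinite multitwists are limits of automorphisms of $A$. Taking $B=A$, we see that $\Aut(A)$ is dense in $\Aut(\widehat A)$.

If $A$ does not split over $\Z$, then it fixes a vertex of $T$, which must be a leaf. Taking this leaf as $v_0$ gives $\tau=\mathrm{id}$. So $\Out(A)\to\Out(\widehat A)$ is onto. It is also injective. Indeed, if $x\in\widehat A$ normalises $A$, then $A$ fixes both $A$ and $xA$ in $\widehat A/A$, and so $x\in A$ by Lemma~\ref{leaves}(3).
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{E}]
Let $(A,\varphi_A)$ and $(B,\varphi_B)$ be the mapping tori of $\Phi$ and $\Psi$. A conjugacy in $\Out(\widehat F_n)$ gives an isomorphism $\Theta\colon\widehat A\to\widehat B$ with $\widehat\varphi_B\circ\Theta=\widehat\varphi_A$ \cite[Section~8]{HK25}. By Theorem~\ref{B}, write $\Theta=\ad_x\circ\,\widehat\theta\circ\tau_\nu$ with $\nu\in\hZ^m$.

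Evaluate the equation $\widehat\varphi_B\circ\widehat\theta\circ\tau_\nu=\widehat\varphi_A$ on a finite generating set of $A$. By \eqref{twist}, this is a system of linear equations in $\nu$ with integer coefficients. It is soluble over $\hZ$, so it has a solution $\nu'\in\Z^m$.

Then $\theta\circ\tau_{\nu'}\colon A\to B$ is an isomorphism which pulls $\varphi_B$ back to $\varphi_A$. Its restriction to the fibre conjugates $\Phi$ to $\Psi$.
\end{proof}

For Corollary~\ref{D} we need two further results.

\begin{thm}[Xu \cite{Xu26}]\label{Xu}
Lattices in $\mathrm{PSL}_2(\mathbb C)$ with isomorphic profinite completions are isomorphic. For each such lattice $G$, the natural map $\Out(G)\to\Out(\widehat G)$ is an isomorphism.
\end{thm}

Let $\underline w$ be a finite family of pairwise non-conjugate maximal cyclic subgroups of a free group $F$. Its \emph{elevations} to a subgroup $F'$ are the $F'$-conjugacy classes of non-trivial intersections of $F'$ with conjugates of members of $\underline w$.

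\begin{thm}[Wilton {\cite[Theorem~F]{Wil18}}]\label{Wilton}
If $F$ is non-abelian and has no free splitting relative to $\underline w$, then there is a compact surface $\Sigma$ with boundary, and an embedding $\pi_1\Sigma\le F$, such that the boundary components are distinct elevations of $\underline w$ to $\pi_1\Sigma$.
\end{thm}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $A$ be irreducible, and let $B$ be a free-by-cyclic group with the same completion $\Pi$. If the monodromy of $A$ is atoroidal, apply Theorem~\ref{A}. If it has finite order, then $A$ has non-trivial centre, and $A\cong B$ by \cite{BP25}.

Otherwise the monodromy is induced by a pseudo-Anosov homeomorphism of a compact surface with one orbit of boundary components \cite[Theorem~A.4]{Mut21}. So $A=\pi_1M$ for a hyperbolic $3$-manifold $M$ with one cusp. We show that $B$ is virtually a lattice in $\mathrm{PSL}_2(\mathbb C)$.

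\emph{Step 1: cusp subgroups of $B$.} Let $K\le\Pi$ be an open normal subgroup corresponding to an orientable cover of $M$. The closures of its cusp subgroups form a malnormal family in $K$, and every subgroup isomorphic to $\hZ^2$ is conjugate into one of them \cite[Lemma~4.5 and Theorem~9.3]{WZ17}.

By \cite[Theorem~C and Section~2.4]{HK25}, $K\cap B$ contains a copy of $\Z^2$, and its closure is $\hZ^2$. The centraliser in $K$ of a non-trivial element $q$ of this subgroup is therefore a conjugate of a cusp closure. Every finite index subgroup of $B$ is conjugacy separable \cite{DHKT25}. So this centraliser is the closure of the centraliser of $q$ in $K\cap B$ \cite[Proposition~3.2]{Min12}.

The group $\Pi=KB$ permutes the cusps of the cover transitively. We thus obtain subgroups $Q_1,\dots,Q_m\cong\Z^2$ of $K\cap B$ whose closures represent the cusp closures up to conjugacy in $K$.

Let $K\cap B=F\rtimes\langle t\rangle$. The conjugates of the $Q_i$ meet $F$ in maximal cyclic subgroups, which form finitely many $F$-conjugacy classes $\underline w$. Any periodic maximal cyclic subgroup of $F$ lies in a copy of $\Z^2$. So its closure is conjugate in $\overline F$ into the closure of a member of $\underline w$. By (S4) for $F$, it belongs to $\underline w$.

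\emph{Step 2: the fibre is virtually a surface.} Let $F'\le F$ have finite index. Choose $n$ such that $t^n$ normalises $F'$, fixes each elevation of $\underline w$, and acts trivially on $H_1(F';\F_2)$. Put $G'=F'\rtimes\langle t^n\rangle$, and let $M'$ be the corresponding compact cover of $M$.

Free-by-cyclic groups and $\Z^2$ are good in the sense of Serre \cite[Section~5]{HK25}. Hence $H_2(G';\F_2)\cong H_2(M';\F_2)$, and the elevations of the $Q_i$ correspond to the boundary tori. The Wang sequence identifies $H_2(G';\F_2)$ with $H_1(F';\F_2)$, and takes these elevations to those of $\underline w$. By Poincar\'e duality for $M'$,
\begin{equation}\label{onerelation}
\begin{gathered}
\text{the elevations of $\underline w$ satisfy exactly one non-trivial linear relation}\\
\text{in $H_1(F';\F_2)$, namely that their sum is zero.}
\end{gathered}
\end{equation}

In particular, $\underline w$ is not part of a basis of $F$. So Theorem~\ref{Wilton} applies to some factor of the Grushko decomposition of $F$ relative to $\underline w$, and gives a surface $\Sigma$. By Marshall Hall's theorem, $\pi_1\Sigma$ is a free factor of some finite index subgroup $F'$. The boundary components are distinct elevations to $F'$, and their sum is zero modulo $2$.

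If $\pi_1\Sigma\ne F'$, then $\Sigma$ has two distinct lifts to some index two subgroup of $F'$. These give two relations, contradicting \eqref{onerelation}. So $F'=\pi_1\Sigma$, and by \eqref{onerelation} every elevation is a boundary component. Passing to a double cover, we may assume that $\Sigma$ is orientable.

By the Dehn--Nielsen--Baer theorem, a power of $t$ acts on $F'$ as an orientation-preserving homeomorphism of $\Sigma$. By Step 1, its only periodic conjugacy classes are peripheral. So it is pseudo-Anosov, and its mapping torus is hyperbolic by Thurston's theorem.

\emph{Step 3: conclusion.} There is now an open normal subgroup $N\le\Pi$ such that $N\cap A$ and $N\cap B$ are both lattices in $\mathrm{PSL}_2(\mathbb C)$. By Theorem~\ref{Xu}, after conjugating $B$ we have $N\cap A=N\cap B$. Call this group $G$.

The centre of $N$ is trivial, because the cusp closures are malnormal. Also $\Out(G)\to\Out(N)$ is injective. So $G$ is its own normaliser in $N$. Since $\Pi=NA=NB$, both $A$ and $B$ equal the normaliser of $G$ in $\Pi$. Hence $A=B$.
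\end{proof}

\end{document}
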